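\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\calt}{\mathcal T}
\newcommand{\calq}{\mathcal Q}
\newcommand{\calh}{\mathcal H}
\newcommand{\cala}{\mathcal A}
\newcommand{\caln}{\mathcal N}
\newcommand{\frd}{\mathfrak d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\title{A stable self-confined equilibrium for the free boundary problem of magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct a smooth static solution of the three-dimensional free boundary problem of ideal magnetohydrodynamics which satisfies the Taylor sign condition and is nonlinearly stable. No wall, external field, gravity or surface tension is present. The solution fills a solid torus, and it is a strict local minimizer of the energy in $L^2$, modulo rigid motions, among all frozen-in deformations. Smooth flows which start from such a deformation, close to the equilibrium, stay close to a rigid copy of it for as long as they exist. No symmetry of the flow is assumed. The conclusion extends to a compressible heat-conducting gas, uniformly in the Mach number.
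\end{abstract}

\section{Introduction}
We study a bounded body of perfectly conducting fluid which occupies a moving domain $\mathcal D_t\subset\mathbb R^3$. At low Mach number its velocity $v$, magnetic field $B$, temperature $\calt$ and total pressure $q=p+\frac12|B|^2$ satisfy
\begin{equation}\label{eq:LM}
\begin{aligned}
&\calt^{-1}D_tv-B\cdot\nabla B=-\nabla q,\qquad D_tB-B\cdot\nabla v=-(\divg v)B,\\
&D_t\calt=\calt\Delta\calt,\qquad\divg v=\Delta\calt,\qquad\divg B=0,
\end{aligned}
\end{equation}
where $D_t=\partial_t+v\cdot\nabla$. The surface is carried by the flow and, with $N$ its outer normal,
\begin{equation}\label{eq:BC}
B\cdot N=0,\qquad\calt=1,\qquad q=0\qquad\text{on }\partial\mathcal D_t.
\end{equation}
For $\calt\equiv1$ this is the free boundary problem of incompressible ideal magnetohydrodynamics (MHD).

The short time theory rests on the Taylor sign condition $-\partial_Nq>0$, without which the problem can be ill-posed \cite{HaoL}. The geometric energy estimates of Christodoulou and Lindblad \cite{CLin} were carried over to incompressible MHD in \cite{HLuo} and to heat-conducting low Mach number flow in \cite{LZeng}. Zhang \cite{Zhang} proves a priori estimates and a blow up criterion for the coupled system (\ref{eq:LM}). For $\calt\equiv1$, local solutions are constructed in \cite{GWang}, and at sharp regularity in domains of any topology in \cite{IPTT}. Global stability has been obtained for a two-dimensional plasma-vacuum problem in \cite{Cai}.

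These results leave open the question of confinement: can a bounded three-dimensional plasma be held together stably by its own magnetic field? Equilibria do exist. Rings in which the tension of a toroidal field balances the hoop force go back to Shafranov \cite{Shaf}. Rigorous examples are provided by the compactly supported steady Euler flows of \cite{Gav,CLV,DEP,EF}, read as magnetic fields; see also \cite{CDG}. Their stability is a different matter. Numerical experiments suggest that some toroidal ``magnetic bubbles'' are stable \cite{Gru,Smiet}, and Gruzinov \cite{Gru} points out how hard it is to control arbitrary displacements. In the plane, energy minimizers are obtained by rearranging the stream function; see Hao \cite{Hao}, where the breakdown of that method in three dimensions is also discussed. To our knowledge, no three-dimensional equilibrium of (\ref{eq:LM})-(\ref{eq:BC}) has been proved to be nonlinearly stable. In this paper we construct one.

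There is a simple reason to expect instability. A thin ring in equilibrium carries, to leading order, no net tension, so nothing obvious resists a long kink, while a twisted field tends to drive one. Our ring has a thin core with a strong toroidal field, surrounded by a sleeve whose field is almost poloidal. The tension of the core cancels the axial compression of the sleeve. A kink of wave number $k$ feels the whole tension, but only the compression within distance about $1/k$ of the core, so the net force is restoring. A weak reversed field in the sleeve cancels the twisting moment.

\subsection{Main results}

A \emph{static solution} is a triple $(\Omega,B_*,p_*)$, smooth up to the boundary, such that $v=0$, $\calt=1$, $B=B_*$ and $q=q_*=p_*+\frac12|B_*|^2$ solve (\ref{eq:LM})-(\ref{eq:BC}) in $\Omega$. In particular $\curl B_*\times B_*=\nabla p_*$.

\begin{definition}
A deformation is a smooth orientation preserving diffeomorphism $\Phi$ of $\mathbb R^3$. Extend $B_*,p_*$ by zero and put
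\[
\Omega_\Phi=\Phi(\Omega),\qquad B_\Phi\circ\Phi=\frac{B_*\cdot\nabla\Phi}{\det\nabla\Phi},\qquad p_\Phi\circ\Phi=p_*,\qquad
E(\Phi)=\int_{\Omega_\Phi}\tfrac12|B_\Phi|^2-p_\Phi\,dx.
\]
With $R$ ranging over the rigid motions, define
\[
\frd_0(\Phi)=\Vert B_\Phi-B_*\Vert_{L^2(\mathbb R^3)}+\Vert p_\Phi-p_*\Vert_{L^2(\mathbb R^3)},\qquad\frd(\Phi)=\inf_R\frd_0(R\circ\Phi).
\]
\end{definition}
For volume preserving $\Phi$, $E$ is the magnetic energy plus a constant. Our first result is the following.

\begin{theorem}\label{thm:main}
There are a static solution on a solid torus of revolution $\Omega$, with $p_*<0$ on $\overline\Omega$ and $-\partial_Nq_*>0$ on $\partial\Omega$, and constants $c_0,\epsilon_0>0$ such that
\begin{equation}\label{eq:main}
E(\Phi)-E(\id)\geq c_0\,\frd(\Phi)^4
\end{equation}
for every deformation with $\frd(\Phi)\leq\epsilon_0$.
\end{theorem}
\textbf{Remark. }No bound on $\Phi$ or its derivatives is assumed. Thus $\Omega_\Phi$ may have long filaments and $B_\Phi$ may have arbitrarily strong currents. In particular $B_*$ is a local minimizer in $\mathbb R^3$ for the variational problem of Arnold and Moffatt \cite{Arn,Mof}.\\[2mm]
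\textbf{Remark. }A toroidal boundary is forced. For a static solution $-\partial_Nq_*$ is the second fundamental form evaluated on $B_*$, so the Taylor sign condition makes $B_*$ a tangent field without zeros.\\[2mm]
Consider now a smooth solution whose initial field is \emph{frozen-in}, that is, $(\mathcal D_0,B_0)=(\Omega_{\Phi_0},B_{\Phi_0})$ for some deformation $\Phi_0$. Extend $v$ smoothly with compact support and compose its flow with $\Phi_0$. This gives deformations $\Phi_t$ with $(\mathcal D_t,B(t))=(\Omega_{\Phi_t},B_{\Phi_t})$.

\begin{theorem}\label{thm:dyn}
There are $\epsilon_1,C>0$ with the following property. Let a smooth solution of (\ref{eq:LM})-(\ref{eq:BC}) on $[0,T)$, $T\leq\infty$, have a frozen-in initial field, $\calt_0\equiv1$, and $\epsilon:=\Vert v_0\Vert_{L^2}+\frd(\Phi_0)\leq\epsilon_1$. Then for all $t<T$
\[
\Vert v(t)\Vert_{L^2(\mathcal D_t)}+\inf_R\Big(\Vert B(t)-B_R\Vert_{L^2(\mathbb R^3)}^2+|\mathcal D_t\triangle R(\Omega)|\Big)\leq C\epsilon.
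\]
\end{theorem}
System (\ref{eq:LM}) is the formal limit, as the Mach number $\mathsf M$ tends to zero and with $\varkappa=c_v+1$, of the induction equation coupled with
\begin{equation}\label{eq:full}
\begin{aligned}
&D_t\rho=-\rho\divg v,\qquad\rho D_tv-B\cdot\nabla B=-\nabla q,\\
&c_v\rho D_t\calt+\rho\calt\divg v=\varkappa\Delta\calt,\qquad q=\mathsf M^{-2}(\rho\calt-1)+\tfrac12|B|^2.
\end{aligned}
\end{equation}
Here (\ref{eq:BC}) describes a gas under a constant ambient pressure. Our equilibrium solves (\ref{eq:full}) with $\rho=1+\mathsf M^2p_*$. For this system the density and the temperature may be perturbed as well.

\begin{theorem}\label{thm:gas}
Let $c_v>0$, $\varkappa\geq0$ and $\mathsf M^2\max|p_*|<1$. For a smooth solution of (\ref{eq:full}), (\ref{eq:BC}) on $[0,T)$ with $\rho,\calt>0$ and a frozen-in initial field, put $\hat\rho=1+\mathsf M^2p_{\Phi_t}$ and
\[
\mathcal R(t)=\int_{\mathcal D_t}\frac{\rho|v|^2}2+\frac{c_v\rho(\calt-1-\log\calt)+\rho\log(\rho/\hat\rho)-\rho+\hat\rho}{\mathsf M^2}\,dx\geq0.
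\]
If $\frd(\Phi_0)<\epsilon_0$ and $\mathcal E_0:=\mathcal R(0)+E(\Phi_0)-E(\id)<c_0\epsilon_0^4$, then $\mathcal R(t)+c_0\frd(\Phi_t)^4\leq\mathcal E_0$ for all $t<T$.
\end{theorem}
\textbf{Remark. }These are stability statements in the energy norm; we do not prove that solutions stay smooth. Frozen-in perturbations are those of the classical energy principle \cite{BFKK}. We do not treat perturbations which change the topology of the field, nor $\calt_0\not\equiv1$ in the limit system (\ref{eq:LM}), whose energy is not conserved. Since $B_*\neq0$ on $\partial\Omega$, our ring carries a surface current, unlike the bubbles of \cite{Gru}.\\[2mm]
Let us mention the two main difficulties. Firstly, for a ring of large radius $1/\delta$ the second variation has size $\delta^4$ on the longest kinks. We avoid a fourth order expansion in $\delta$. The problem reduces to a $2\times2$ matrix, and Euclidean invariance prescribes so many zeros of its entries that its sign is determined by the straight column.

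Secondly, the energy does not control $\nabla\Phi$, so $E$ cannot be expanded in $\Phi$. In the spirit of the energy-Casimir method \cite{HMRW}, we use helicities weighted by the flux label, as in \cite{BD}, to obtain an exact identity for $E$. Helicities fix only products of toroidal and poloidal fluxes, which is not enough here. We separate the two fluxes by using the closed field lines of the sleeve, whose linking numbers with the core are integers.

Section \ref{sec:pre} states two propositions, and section \ref{sec:pf} deduces the theorems from them. Section \ref{sec:col} treats the straight column. The propositions are proved in sections \ref{sec:ring} and \ref{sec:lin}.

\section{Preliminaries}\label{sec:pre}

\subsection{Geometric aspects}

For small $\delta>0$ we use the positively oriented coordinates $(y_1,y_2,z)$ given by
\[
x=\big((\delta^{-1}+y_1)\cos\delta z,\ -(\delta^{-1}+y_1)\sin\delta z,\ y_2\big),\qquad z\in\mathbb R/2\pi\delta^{-1}\mathbb Z.
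\]
The metric is $|dy|^2+\varpi^2dz^2$ with $\varpi=1+\delta y_1$. For bounded $y$ it also makes sense for small $\delta\leq0$, and $\delta=0$ is the straight column. Polar coordinates of $y$ are $(r,\theta)$, and $\mathbb D$ is the unit disc. We take $\Omega=\{y\in\Sigma\}$ and
\begin{equation}\label{eq:B}
B=\nabla z\times\nabla\psi+G(\psi)\nabla z,\qquad p=p(\psi),\qquad\psi=\psi(y).
\end{equation}
Then $\curl B\times B=\nabla p$ reduces to the Grad--Shafranov equation
\begin{equation}\label{eq:GS}
\varpi\divg_y(\varpi^{-1}\nabla_y\psi)+GG'(\psi)+\varpi^2p'(\psi)=0.
\end{equation}
From now on we drop the star from the static solution. The function $\psi$ will take values in $[0,\sigma_b]$, with $\psi=\sigma_b$ on $\partial\Omega$. Outside $\Omega$ we put $\psi=\sigma_b$ and $q=0$. We write $\psi_\Phi=\psi\circ\Phi^{-1}$, and $a=-\partial_Nq$ on $\partial\Omega$.

\subsection{Weighted helicities}

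A \emph{weight} is a smooth function on $[0,\sigma_b]$. It is \emph{interior} if it vanishes near $\sigma_b$. We write
\[
f_2\prec f_1\quad\text{if}\quad\max\supp f_2<\min\supp f_1\ \text{ and }\ G=0\text{ on }\supp f_1.
\]
For interior $f$, $A_f$ denotes a smooth field on $\mathbb R^3$ with $\curl A_f=f(\psi)B$. Given a deformation, define
\[
\tilde B_f=f(\psi_\Phi)B_\Phi-f(\psi)B,\qquad\ell(f_1,f_2)=\int\tilde B_{f_1}\cdot A_{f_2}\,dx.
\]
The field $B_\Phi$ is divergence free and tangent to $\partial\Omega_\Phi$ and to the level sets of $\psi_\Phi$. Hence
\begin{equation}\label{eq:gauge}
\int B_\Phi\cdot(\nabla_x\chi)(x,\psi_\Phi(x))\,dx=0\qquad\text{for all smooth }\chi(x,\sigma),
\end{equation}
and $\ell$ does not depend on the choice of $A_{f_2}$. For compactly supported divergence free fields in $L^2$ let $H(V_1,V_2)=\int V_1\cdot\curl^{-1}V_2\,dx$, where $\curl^{-1}$ is the Biot--Savart operator. This form is symmetric and invariant under deformations. Therefore, for interior weights,
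\begin{equation}\label{eq:hel}
\ell(f_1,f_2)+\ell(f_2,f_1)=-H(\tilde B_{f_1},\tilde B_{f_2}).
\end{equation}

\begin{proposition}\label{prop:ring}
For all small $\delta>0$ there is a static solution of the form (\ref{eq:B}) with the following properties.\\
(i) $\Sigma$ is diffeomorphic to a disc, and the only critical point of $\psi$ in $\overline\Sigma$ is a nondegenerate minimum. Moreover $G$ is interior, $p<0<p'$, $q>0$ in $\Omega$, and $a>0$.\\
(ii) There are a weight $h$ and interior weights $g,\vartheta,\kappa,f_0$ with
\[
\vartheta=1\text{ on }\supp g,\qquad g\prec(1-\vartheta)h,\qquad g\prec f_0,\qquad\kappa\prec f_0,
\]
bounded potentials $A_g,A_{\vartheta h},A_{f_0}$, and $\chi_*\in C_c^\infty(\mathbb R^3\times[0,\sigma_b])$ such that
\begin{equation}\label{eq:A}
A(x,\sigma)=h(\sigma)A_g(x)+g(\sigma)A_{\vartheta h}(x)+\kappa(\sigma)A_{f_0}(x)+\nabla_x\chi_*(x,\sigma)
\end{equation}
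satisfies $A(x,\psi(x))=B(x)$ in $\Omega$. Also $A_g\cdot B>0$ on $\overline\Omega\cap\{\psi\geq\max\supp g\}$.\\
(iii) On $\mathbb R^3\times[0,\sigma_b]$ we have, for some $c>0$,
\begin{equation}\label{eq:W}
W(x,\sigma):=q(x)-p(\sigma)-\tfrac12|A(x,\sigma)|^2\geq c\big((\sigma-\psi(x))^2+\min\{1,\dist(x,\Omega)\}\big).
\end{equation}
\end{proposition}
The function $W$ plays the role of a Weierstrass excess function. It vanishes on the graph $\{\sigma=\psi(x),\ x\in\Omega\}$, and hence so do its first derivatives. Note also that
\begin{equation}\label{eq:mu}
\begin{gathered}
\curl_xA=\mu(\sigma,\psi)B,\\
\mu(\sigma,\sigma')=h(\sigma)g(\sigma')+g(\sigma)(\vartheta h)(\sigma')+\kappa(\sigma)f_0(\sigma'),\qquad\mu(\sigma,\sigma)=2gh(\sigma).
\end{gathered}
\end{equation}

\subsection{The second variation}

In integrals over $\Omega$ or $\partial\Omega$, a function of $(x,\sigma)$ written without arguments is first differentiated as indicated and then evaluated at $\sigma=\psi(x)$. For $u=(Q,X,\eta)\in L^2(\Omega)^3\times L^2(\Omega)\times L^2(\partial\Omega)$ put
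\[
V_f=f(\psi)Q-f'(\psi)XB.
\]
Here $Q$, $-X$ and $\eta$ stand for the variations of $B$, $\psi$ and $\partial\Omega$. Let $\calh$ be the space of those $u$ which satisfy
\begin{align}
\int_\Omega Q\cdot\nabla_x\chi-XB\cdot\nabla_x\partial_\sigma\chi\,dx+\int_{\partial\Omega}\eta B\cdot\nabla_x\chi\,dS&=0\quad\text{for all smooth }\chi(x,\sigma),\label{eq:C1}\\
\int_\Omega V_f\cdot\nabla z\,dx&=0\quad\text{for all interior }f.\label{eq:C2}
\end{align}
By (\ref{eq:C1}), $V_f$ is divergence free in $\mathbb R^3$ for interior $f$. Define $\calq=P-K$, where
\[
\begin{aligned}
P(u)&=\int_\Omega|Q+X\partial_\sigma A|^2+W_{\sigma\sigma}X^2\,dx+\int_{\partial\Omega}a\eta^2\,dS,\\
K(u)&=2H(V_g,V_{\vartheta h})+2H(V_\kappa,V_{f_0}).
\end{aligned}
\]
By (\ref{eq:W}), $P$ is equivalent to the square of the $L^2$ norm. A smooth vector field $\xi$ on $\overline\Omega$ gives the element $u_\xi=(\curl(\xi\times B),\xi\cdot\nabla\psi,\xi\cdot N)$ of $\calh$, for which $V_f=\curl(f(\psi)\xi\times B)$. Hence the bilinear form of $K$ satisfies
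\begin{equation}\label{eq:Kxi}
K(u_\xi,u)=\int_\Omega\mu(\psi,\psi)\,(\xi\times B)\cdot Q\,dx,\qquad u\in\calh.
\end{equation}

\begin{proposition}\label{prop:lin}
The objects in Proposition \ref{prop:ring} can be chosen so that, for all small $\delta>0$, we have $\calq\geq0$ on $\calh$, and $\calq(u)=0$ only if $u=u_\xi$ for a Killing field $\xi$.
\end{proposition}

\section{Proof of Theorems \ref{thm:main}--\ref{thm:gas}}\label{sec:pf}

Fix $\delta$ such that both propositions hold.

\subsection{An identity for the energy}

For a deformation $\Phi$ put $e=|B_\Phi-A(x,\psi_\Phi)|^2+2W(x,\psi_\Phi)$ on $\Omega_\Phi$, and
\[
d^2=\int_{\Omega_\Phi}e\,dx+2\int_{\Omega\setminus\Omega_\Phi}q\,dx.
\]
Since $p<0<p'$, we have $|\Omega_\Phi\triangle\Omega|\leq C\frd_0^2$ and $d\leq C\frd_0$. We assume $d\leq1$ from now on. By (\ref{eq:W}) and $q\geq c\dist(\cdot,\partial\Omega)$ in $\Omega$,
\begin{equation}\label{eq:basic}
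\frd_0^2+|\Omega_\Phi\triangle\Omega|\leq Cd,\qquad\Vert\tilde B_f\Vert_{L^2}\leq C_fd\quad\text{for interior }f.
\end{equation}
For the last bound, note that $|f(\psi)B|^2\leq Cq$ on $\Omega\setminus\Omega_\Phi$, while on $\Omega_\Phi$
\begin{equation}\label{eq:Bf}
\tilde B_f=f(\psi_\Phi)\big(B_\Phi-A(x,\psi_\Phi)\big)+(fA)(x,\psi_\Phi)-(fA)(x,\psi).
\end{equation}
On $\Omega_\Phi$ we have $\frac12|B_\Phi|^2-p_\Phi=\frac12e-q+A(x,\psi_\Phi)\cdot B_\Phi$. Integrating and using (\ref{eq:A}), (\ref{eq:gauge}), we obtain
\begin{equation}\label{eq:id}
E(\Phi)-E(\id)=\tfrac12d^2+\ell(h,g)+\ell(g,\vartheta h)+\ell(\kappa,f_0).
\end{equation}

\subsection{Estimate on closed field lines}

\begin{lemma}\label{lem:link}
If $f_2\prec f_1$ and $g\prec f_1$, then $|\ell(f_1,f_2)|\leq Cd^{8/3}$.
\end{lemma}
\textit{Proof: }Choose $\sigma'<\min\supp f_1$ with $\supp f_2\cup\supp g\subset[0,\sigma']$, and let $\mathcal C=\{\psi\leq\sigma'\}$. For $\sigma\in\supp f_1$ the curves $\gamma=\Phi(\overline\Omega\cap\{\psi=\sigma,\ z=\mathrm{const}\})$ are closed lines of $B_\Phi$. Parametrize them by $\dot\gamma=B_\Phi$ and let $\tau(\gamma)$ be the period. On the region they fill we have $dx=dt\,d\sigma\,dz$.

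For $f\in\{f_2,g\}$ let $F_f$ be the flux of $f(\psi)B$ through $\Sigma$, and $\tilde A_f=\curl^{-1}\tilde B_f$. Then $F_g>0$, and $\Vert\tilde A_f\Vert_{L^6}\leq Cd$ by (\ref{eq:basic}). Stokes' theorem on the $\Phi$-image of a meridional disc gives $\oint_\gamma(A_f+\tilde A_f)=F_f$, that is,
\begin{equation}\label{eq:Delta}
\Delta_f(\gamma):=\oint_\gamma A_f-F_f=-\oint_\gamma\tilde A_f.
\end{equation}
If $\gamma$ avoids $\mathcal C$, then $\oint_\gamma A_f=nF_f$, where the integer $n$ is the linking number of $\gamma$ with $\mathcal C$. Call $\gamma$ good if it avoids $\mathcal C$ and $n=1$. Let $S$ be the union of the other lines. Since $\Delta_{f_2}=0$ on good lines,
\begin{equation}\label{eq:ellS}
\ell(f_1,f_2)=\iint f_1(\sigma)\Delta_{f_2}(\gamma)\,d\sigma dz=-\int_Sf_1(\psi_\Phi)B_\Phi\cdot\tilde A_{f_2}\,dx.
\end{equation}
Put $e_\gamma=\int_0^\tau e(\gamma(t))dt$. We claim that
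\begin{equation}\label{eq:tau}
\tau\leq C(e_\gamma+|\Delta_g|)\qquad\text{for }\gamma\subset S.
\end{equation}
Along all our lines $A_g\cdot B_\Phi\geq c-Ce$. Where $e$ is small this follows from (\ref{eq:W}) and $A_g\cdot B>0$, and elsewhere from $|B_\Phi|\leq C+\sqrt e$. Thus $c\tau\leq F_g+|\Delta_g|+Ce_\gamma$, and it suffices to bound $e_\gamma+|\Delta_g|$ from below for $\gamma\subset S$.

We may suppose $|\Delta_g|\leq F_g/2$ and $e_\gamma\leq1$. Then $\gamma$ meets $\mathcal C$, and $F_g/2\leq\oint_\gamma A_g\leq C(\tau+\sqrt\tau)$ gives $\tau\geq c$. The Lipschitz function $\phi(t)=\psi(\gamma(t))-\sigma$ satisfies $|\phi|+|\phi'|\leq C\sqrt e$, because $A(x,\sigma)\cdot\nabla\psi=O(|\sigma-\psi|)$ in $\Omega$. Hence
\[
(\sigma-\sigma')^2\leq\max\phi^2\leq\int_0^\tau\tau^{-1}\phi^2+2|\phi\phi'|\,dt\leq Ce_\gamma,
\]
which proves (\ref{eq:tau}). Finally, H\"older's inequality gives
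\[
\int_S|B_\Phi||\tilde A_f|\,dx\leq Cd\big(|S|^{5/6}+d|S|^{1/3}\big).
\]
Integrate (\ref{eq:tau}) in $d\sigma dz$ and use (\ref{eq:Delta}). We get $|S|\leq C(d^2+d|S|^{5/6}+d^2|S|^{1/3})$, so $|S|\leq Cd^2$. The lemma now follows from (\ref{eq:ellS}). $\Box$\\[2mm]
Write $h=\vartheta h+(1-\vartheta)h$ in (\ref{eq:id}). Use (\ref{eq:hel}) twice, and apply the lemma to $\ell((1-\vartheta)h,g)$ and $\ell(f_0,\kappa)$. The result is
\begin{equation}\label{eq:id2}
E(\Phi)-E(\id)=\tfrac12d^2-H(\tilde B_g,\tilde B_{\vartheta h})-H(\tilde B_\kappa,\tilde B_{f_0})+O(d^{8/3}).
\end{equation}
For interior $f$, the part of $\{\tilde B_f\neq0\}$ outside $\Omega$ has measure $O(d^2)$ by (\ref{eq:W}). Thus
\begin{equation}\label{eq:out}
\Vert\tilde B_f\Vert_{L^{6/5}(\mathbb R^3\setminus\Omega)}\leq Cd^{5/3},\qquad H(\tilde B_{f_1},\tilde B_{f_2})=O(d^2).
\end{equation}

\subsection{Completion of the proof}

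\textit{Proof of Theorem \ref{thm:main}: }Suppose that (\ref{eq:main}) fails. Then there are $\Phi_j$ with $\frd_0(\Phi_j)\to0$ and $E(\Phi_j)-E(\id)<j^{-1}\frd(\Phi_j)^4$. We write $\Omega_j,B_j,\psi_j,d_j$ for the associated quantities.

A Killing field $\xi$ with $\xi\cdot\nabla g(\psi)=0$ is tangent to a torus of revolution. It therefore generates rotations about the axis, and $u_\xi=0$. So the functions $\xi\cdot\nabla g(\psi)$ form a space of dimension five. After composing $\Phi_j$ with rigid motions which tend to the identity, we may assume
\begin{equation}\label{eq:orth}
\int\big(g(\psi_j)-g(\psi)\big)\,\xi\cdot\nabla g(\psi)\,dx=0\qquad\text{for all Killing fields }\xi.
\end{equation}
Indeed, as functions of the rigid motion, these five integrals converge in $C^1$ to those for $\Phi=\id$. Transversally to the axial rotations, the differential of the latter is a Gram matrix, so the inverse function theorem applies. By (\ref{eq:basic}) we have $d_j>0$ and $E(\Phi_j)-E(\id)\leq Cj^{-1}d_j^2$.

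Define
\[
\begin{gathered}
Z_j=\frac{B_j-A(x,\psi_j)}{d_j}\mathbf 1_{\Omega_j},\qquad X_j=\frac{\psi-\psi_j}{d_j}\mathbf 1_{\Omega_j},\\
\eta_j(\bar x)=\frac1{d_j}\int_{|n|<\sqrt{d_j}}(\mathbf 1_{\Omega_j}-\mathbf 1_\Omega)(\bar x+nN)\,dn,\qquad\bar x\in\partial\Omega.
\end{gathered}
\]
The part of $\Omega_j\triangle\Omega$ outside this collar has measure $O(d_j^{3/2})$. On the inner half of the collar $q=a|n|+O(n^2)$. Since $\nabla_xW=0$ on the graph, the exterior normal derivative of $W(\cdot,\sigma_b)$ on $\partial\Omega$ equals $a$. On the outer half we therefore have
\[
W(x,\sigma)\geq c(\sigma-\sigma_b)^2+n(a-C|\sigma-\sigma_b|)-Cn^2\geq an-C'n^2.
\]
Every measurable $I\subset(0,\infty)$ satisfies $2\int_In\,dn\geq|I|^2$. Hence
\[
2\int_{\Omega_j\setminus\Omega}W(x,\psi_j)\,dx+2\int_{\Omega\setminus\Omega_j}q\,dx\geq(1-o(1))\,d_j^2\int_{\partial\Omega}a\eta_j^2\,dS.
\]
So $(Z_j,X_j,\eta_j)$ is bounded in $L^2$. Along a subsequence it has a weak limit $(Z,X,\eta)$, where $Z,X$ vanish outside $\Omega$. Put $Q=Z-X\partial_\sigma A$ and $u=(Q,X,\eta)$. The quotient $2W(x,\psi_j)/(\psi_j-\psi)^2$ converges to $W_{\sigma\sigma}$ boundedly and in measure on $\Omega$. Lower semicontinuity then gives $P(u)\leq1$.

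Next we check that $u\in\calh$. Let $\chi$ have compact support and put $\Xi=A\cdot\nabla_x\chi$. Subtracting the identities (\ref{eq:gauge}) for $\Phi_j$ and $\id$, we find
\[
\int Z_j\cdot\nabla_x\chi(x,\psi_j)+\int_{\Omega_j}\frac{\Xi(x,\psi_j)-\Xi(x,\psi)}{d_j}+\int\frac{\mathbf 1_{\Omega_j}-\mathbf 1_\Omega}{d_j}\,\Xi(x,\psi)=0.
\]
The limit is $\int_\Omega(Z\cdot\nabla_x\chi-X\partial_\sigma\Xi)+\int_{\partial\Omega}\eta\,\Xi=0$, which is (\ref{eq:C1}). For interior $f$, (\ref{eq:Bf}) shows that $d_j^{-1}\tilde B_f\rightharpoonup V_f$ in $L^2$. Choose an interior $f_1$ with $f\prec f_1$, $g\prec f_1$ and $\int f_1=1$, and take $A_{f_1}=(\int_\psi^{\sigma_b}f_1)\nabla z$. By (\ref{eq:hel}), (\ref{eq:out}) and Lemma \ref{lem:link}, $\ell(f,f_1)=O(d_j^2)$. Dividing by $d_j$ we obtain (\ref{eq:C2}).

By Rellich's theorem $d_j^{-1}\curl^{-1}\tilde B_f$ converges strongly in $L^2(\Omega)$. Together with (\ref{eq:out}), this gives $d_j^{-2}H(\tilde B_{f_1},\tilde B_{f_2})\to H(V_{f_1},V_{f_2})$ for interior weights. Then (\ref{eq:id2}) yields
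\[
K(u)\geq1\geq P(u).
\]
By Proposition \ref{prop:lin}, $u=u_\xi$ for a Killing field $\xi$. Dividing (\ref{eq:orth}) by $d_j$ and passing to the limit, we get $\int(\xi\cdot\nabla g(\psi))^2=0$. Thus $u=0$, which contradicts $K(u)\geq1$. $\Box$\\[2mm]
\textit{Proof of Theorem \ref{thm:dyn}: }By the maximum principle $\calt\equiv1$. Hence $\divg v=0$, and $\frac12\Vert v\Vert_{L^2}^2+E(\Phi_t)$ is constant. By (\ref{eq:id2}) and (\ref{eq:out}), $E(\Phi_0)-E(\id)\leq C\frd(\Phi_0)^2$. Thus $\Vert v\Vert_{L^2}^2+\frd(\Phi_t)^4\leq C\epsilon^2$ as long as $\frd(\Phi_t)\leq\epsilon_0$. Since $\frd(\Phi_t)$ is continuous in $t$, this holds for all $t<T$ if $\epsilon_1$ is small. It remains to use $|\Omega_\Phi\triangle\Omega|\leq C\frd_0(\Phi)^2$. $\Box$\\[2mm]
\textit{Proof of Theorem \ref{thm:gas}: }The equations and boundary conditions give
\[
\begin{aligned}
\frac d{dt}\int_{\mathcal D_t}\tfrac12\rho|v|^2+\tfrac12|B_{\Phi_t}|^2&=\mathsf M^{-2}\int_{\mathcal D_t}(\rho\calt-1)\divg v,\\
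\frac d{dt}\int_{\mathcal D_t}c_v\rho(\calt-1-\log\calt)&=\int_{\mathcal D_t}(\rho-\rho\calt)\divg v-\varkappa|\nabla\log\calt|^2,\\
\frac d{dt}\int_{\mathcal D_t}\rho\log(\rho/\hat\rho)-\rho+1&=\int_{\mathcal D_t}(1-\rho)\divg v,
\end{aligned}
\]
where the last line uses $D_t\hat\rho=0$. Since $1=\hat\rho-\mathsf M^2p_{\Phi_t}$, the sum $\mathcal R(t)+E(\Phi_t)$ is nonincreasing. We conclude by (\ref{eq:main}) and continuity, as before. $\Box$

\section{The straight column}\label{sec:col}

In this section $\delta=0$, $\Sigma=\mathbb D$ and $B=B_\theta(r)e_\theta+B_z(r)e_z$. We put $I=rB_\theta$ and $J=\curl B$, so that $J_z=I'/r$. The equilibrium relations are
\[
\psi=\int_0^rB_\theta,\qquad q=\int_r^1\frac{B_\theta^2}s\,ds,\qquad p_r=-B_zB_z'-J_zB_\theta.
\]
The core has radius $2\ep$, and $t=r/\ep$. Unless stated otherwise, constants are independent of the small parameter $\ep$.

\subsection{The profile}

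Fix smooth even functions $b,g_0,h_0$ of $t$ and numbers $1<t_1<t_2<2$ as follows.
\begin{itemize}
\item $b''(0)<0$, $b'<0$ on $(0,2)$, $b=0$ on $[2,\infty)$, and $16\,b(t_1)<\int_0^1b\,t\,dt$.
\item $g_0=1$ on $[0,t_1]$, $g_0=0$ on $[t_2,\infty)$, and $g_0'\leq0$ in between.
\item $h_0=2$ on $[0,t_1]$, $h_0'<0$ on $(t_1,\infty)$, and $h_0=1+1/t$ for $t\geq2$.
\end{itemize}
Multiply $b$ by a constant so that $\int_0^2g_0b\,t\,dt=1$. Fix a nonzero $\varphi\geq0$ in $C_c^\infty(\frac14,\frac12)$. Define
\begin{equation}\label{eq:profile}
\begin{gathered}
B_z=\Lambda\big(\ep^{-1}b(t)-\ep\beta\varphi(r)\big),\qquad g=\frac{g_0(t)}{\ep\Lambda},\qquad h=h_0(t),\\
\Gamma_f(r)=\int_0^rfB_z\,s\,ds,\qquad I=g\Gamma_h+h\Gamma_g,
\end{gathered}
\end{equation}
where $\beta=O(1)$ is chosen so that $\Gamma_h(1)=0$. Then $\Gamma_h\geq0$. The current $I$ is a fixed function of $t$, independent of $\ep$ and $\Lambda$. It is comparable to $\min\{t^2,1\}$, and it equals $h_0$ for $t\geq t_2$. In particular $J_z<0$ for $t\geq t_2$, and smooth even functions of $r$ are smooth functions of $\psi$. Put
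\[
T_0(r)=\int_0^r(2B_z^2-B_\theta^2)s\,ds,\qquad T_1(r)=2\int_0^rB_\theta B_zs^2\,ds=2\Gamma_g\Gamma_h.
\]
We choose $\Lambda>0$ so that $T_0(1)=0$. Then $\Lambda^2$ is comparable to $\log(1/\ep)$, and both the net tension and the twisting moment vanish:
\begin{equation}\label{eq:T}
T_0(1)=T_1(1)=0.
\end{equation}
Moreover $p_r/r>0$ on $[0,1]$. Indeed, $-B_zB_z'$ dominates for $t\leq t_2$. For $t\geq t_2$ the term $-J_zB_\theta$ is positive, and $-B_zB_z'$ can be negative only on $\supp\varphi$, where
\begin{equation}\label{eq:pr}
p_r\geq c\ep-C\ep^2\Lambda^2\geq c'\ep.
\end{equation}

\subsection{Estimate of the excess function}

Let $\vartheta(r)\in[0,1]$ be smooth, equal to $1$ on $[0,2\ep]\cup[\frac14,\frac12]$, and supported in $[0,3\ep]\cup[\frac15,\frac35]$. Let $f_0\geq0$ be supported in $\frac23<r<\frac34$, with $\int f_0\,d\psi=1$. We label surfaces by their radius $s$, so that $\sigma=\psi(s)$. Put $\mu_0(s,r)=h(s)g(r)+g(s)(\vartheta h)(r)$ and
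\begin{equation}\label{eq:Acyl}
\begin{gathered}
A_\theta(r,s)=\frac{h(s)\Gamma_g(r)+g(s)\Gamma_h(r)}r,\qquad A_z^0(r,s)=B_z(s)-\int_s^r\mu_0(s,\cdot)B_\theta,\\
\kappa(s)=A_z^0(1,s),\qquad A_z(r,s)=\int_r^1\big(\mu_0(s,\cdot)+\kappa(s)f_0\big)B_\theta.
\end{gathered}
\end{equation}
Then $\kappa$ is supported in $[0,\frac12]$, the support conditions in Proposition \ref{prop:ring}(ii) hold, and $A=A_\theta e_\theta+A_ze_z$ has the form (\ref{eq:A}) with $\chi_*=0$. We have $A=B$ for $s=r$, and $A=h(s)r^{-1}e_\theta$ for $r\geq1$.

\begin{lemma}\label{lem:W}
For small $\ep$ we have $W\geq c(\ep)(r^2-s^2)^2$ on $[0,1]^2$.
\end{lemma}
\textit{Proof: }We have $A_z=A_z^0$ for $r\leq\frac23$, and $|A_z|\leq|\kappa|=|A_z^0|$ for $r\geq\frac23$. So we may replace $A_z$ by $A_z^0$. Then $W=0$ for $r=s$ and, with $B$ evaluated at $r$,
\begin{equation}\label{eq:Wr}
\partial_rW=(A_\theta-B_\theta)\Big[\frac{A_\theta+B_\theta}r-\mu_0B_z\Big]+\mu_0B_\theta(A_z^0-B_z).
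\end{equation}
It suffices to show that the smooth function $\partial_rW/(r(r^2-s^2))$ is positive.

Since $r(A_\theta-B_\theta)=(h(s)-h(r))\Gamma_g+(g(s)-g(r))\Gamma_h$, the quotient $(A_\theta-B_\theta)/(r-s)$ is nonnegative, and it is positive for $t>t_1$. For $t\leq t_1$ the function $\mu_0(s,\cdot)$ is constant on $[0,r]$, so $A_\theta/r\geq\frac12\mu_0(s,r)B_z(r)$. The same bound holds for $B_\theta/r$, because $\mu_0(r,r)\geq\mu_0(s,r)$ there. Thus the bracket is nonnegative for $t\leq t_1$. For $t_1\leq t\leq2$ it is at least $\ep^{-2}(\frac14\int_0^1b\,t\,dt-4b(t_1))>0$. For $t\geq2$ it is positive since $B_z\leq0$.

The second term of (\ref{eq:Wr}) vanishes unless $\min\{r,s\}\leq t_2\ep$. In that case let $\varrho=\min\{1,|r^2-s^2|/\ep^2\}$. The difference $B_z(s)-B_z(r)$ has the sign of $r-s$ and modulus at least $c\Lambda\varrho/\ep$, whereas $|\int_s^r\mu_0B_\theta|\leq C\varrho/(\ep\Lambda)$. So the second term divided by $r(r^2-s^2)$ is at least $c(\ep)g(r)$, which is positive for $t\leq t_1$. $\Box$

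\subsection{Estimate of the kink modes}

For $m\in\mathbb Z$ and $k\in\mathbb R$ let $F=kB_z+mB_\theta/r$. For $m\neq0$ and $\xi\in C_c^\infty((0,1])$, Newcomb's functional \cite{New}, with the free surface term, is
\begin{equation}\label{eq:N}
\begin{aligned}
\caln_{m,k}(\xi)=\int_0^1\bigg[\frac{|rF\xi'+(kB_z-mB_\theta/r)\xi|^2}{m^2+k^2r^2}+\Big(F^2-\frac{2J_zB_\theta}r\Big)|\xi|^2\bigg]r\,dr\\
+B_\theta(1)^2|\xi(1)|^2.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:kink}
Let $\ep$ be small. For every $k\neq0$ there is a function $\rho_k$, positive almost everywhere, such that $\caln_{1,k}(\xi)\geq\int_0^1\rho_k|\xi|^2dr$. For $|k|\leq1$,
\begin{equation}\label{eq:k4}
ck^4\leq\inf_{\xi(1)=1}\caln_{1,k}(\xi)\leq Ck^4.
\end{equation}
\end{lemma}
\textit{Proof: }Let $\alpha=krB_z+B_\theta$ and $D=1+k^2r^2$. Expanding the square and integrating the cross term by parts gives
\[
\begin{gathered}
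\caln_{1,k}(\xi)=\int_0^1\frac{r\alpha^2|\xi'|^2+k^2\gamma|\xi|^2}D\,dr+\frac{k^2B_\theta(1)^2}{1+k^2}|\xi(1)|^2,\\
\gamma=2r^2p_r+r\alpha^2+\frac{2r\alpha(\alpha-2B_\theta)}D.
\end{gathered}
\]
Suppose that $Y$ is piecewise $C^1$, jumps only downwards, vanishes near the zeros of $\alpha$ in $(0,1]$, and satisfies
\begin{equation}\label{eq:ric}
\mathcal S:=\gamma-Y'+\frac{2k^2rY}D-\frac{k^2Y^2}{r\alpha^2}>0\quad\text{a.e.},\qquad Y(1)+B_\theta(1)^2\geq0.
\end{equation}
Subtract $(k^2Y|\xi|^2/D)'$ from the integrand and complete the square. We get
\begin{equation}\label{eq:sq}
\caln_{1,k}(\xi)\geq k^2\int_0^1\frac{\mathcal S|\xi|^2}D\,dr+\frac{k^2(Y(1)+B_\theta(1)^2)}{1+k^2}|\xi(1)|^2.
\end{equation}
We shall use the substitution
\begin{equation}\label{eq:sub}
Y=\omega-r^2|B|^2,\qquad\omega=T_0+kT_1+k^2w.
\end{equation}
Since $(r^2|B|^2)'=2rB_z^2-2r^2p_r$, and by (\ref{eq:T}), it gives
\begin{equation}\label{eq:w}
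k^{-2}\mathcal S=r^3B_z^2+\frac{2r\omega}D-\frac{(\omega-r^2|B|^2)^2}{r\alpha^2}-w',\qquad Y(1)+B_\theta(1)^2=k^2w(1).
\end{equation}
Let $r_0=10\ep$. We distinguish four ranges of $k$. The large constants $C_0$ and $k_*\geq8$ are chosen before $\ep$.

(a) $|k|\ep\geq C_0/\Lambda$. For $t\leq t_2$ we have $F^2\geq\ep^{-4}(C_0b(t_2)-C)^2>2J_zB_\theta/r$, and for $t\geq t_2$ we have $J_z<0$. The claim follows directly from (\ref{eq:N}).

In ranges (b) and (c) we have $r_0<1/|k|\leq\frac18$, and we take
\begin{equation}\label{eq:Yout}
Y(r)=\int_r^{1/|k|}\frac{I^2}s+4k^2s\log^2(|k|s)\,ds\quad\text{on }(r_0,1/|k|],\qquad Y=0\quad\text{on }[1/|k|,1].
\end{equation}
On the first interval $B_z=0$, $\gamma>-I^2/r$ and $1\leq I\leq1.1$. Since $4x^2\log^2x\leq4e^{-2}$ for $0<x\leq1$, we have $0\leq Y\leq2|\log(|k|r)|$, and so $\mathcal S>0$. On the second interval $\mathcal S=\gamma$. Where $B_z=0$ we have $\gamma\geq2r^2p_r>0$, because $D\geq2$. On $\supp\varphi$ we have $D\geq5$ and
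\[
\gamma\geq2r^2p_r+r|\alpha|(|\alpha|-4B_\theta/D).
\]
The last term is positive if $|k|\leq\ep^{-1/2}$, since then $\alpha=(1+o(1))B_\theta$. Otherwise it is at least $-CD^{-2}\geq-C\ep^2$, and (\ref{eq:pr}) applies. Thus (\ref{eq:ric}) holds on $(r_0,1]$. It remains to find $Y$ on $(0,r_0]$ with $\mathcal S>0$ and
\begin{equation}\label{eq:match}
Y(r_0)\geq Y(r_0+)=\log\frac1{|k|\ep}+O(1).
\end{equation}

(b) $\Lambda^{-2}\leq|k|\ep\leq C_0/\Lambda$. For $t\leq10$ we have
\[
\ep\gamma\geq\ep(2r^2p_r-2rB_\theta^2)\geq-2\Lambda^2t^2bb'-Ct^3.
\]
Fix $t_2<t_3<t_4<2$ so close to $2$ that $\alpha\geq c/\ep$ for $t_3\leq t\leq10$. Take $Y=0$ for $t\leq t_3$, $Y=\Lambda(t-t_3)$ on $[t_3,t_4]$, and $Y=\Lambda(t_4-t_3)-C_1(t-t_4)$ on $[t_4,10]$. For small $\ep$ we have $0\leq Y\leq\Lambda$, so $k^2Y^2/(r\alpha^2)\leq C/\ep$. Since $-bb'\geq ct$ on $[0,t_4]$, we get $\mathcal S>0$ if $C_1$ is large. Finally (\ref{eq:match}) holds, because its right side is at most $2\log\Lambda+C$.

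(c) $k_*\leq|k|\leq\Lambda^{-2}/\ep$. On $(0,r_0]$, $\alpha$ is now comparable to $r/\ep^2$. Use (\ref{eq:sub}) with $w=-C_2\Lambda^4r^2$. For small $\ep$ we have $|\omega|+r^2|B|^2\leq C\Lambda^2t^2$ with $C$ independent of $C_2$. By (\ref{eq:w}), $k^{-2}\mathcal S\geq(2C_2-C)\Lambda^4r>0$ if $C_2$ is large. Moreover (\ref{eq:T}) gives $Y(r_0)=T_0(r_0)+O(1)=\log(1/\ep)+O(1)$. So (\ref{eq:match}) holds if $k_*$ is large.

(d) $|k|\leq k_*$. On $(0,r_0]$ take the same $w$ as in (c). Continue it to $[r_0,1]$ by solving the Riccati equation $k^{-2}\mathcal S=\ep$. As $\ep\to0$ we have $w(r_0)\to0$ and, pointwise on $[r_0,1]$,
\[
T_0\to\log(1/r),\qquad T_1\to0,\qquad B_z\to0,\qquad r^2|B|^2\to1,\qquad r\alpha\to1.
\]
Here $|T_0|\leq1+2\log(1/r)$, the other quantities are bounded, and $r\alpha\geq\frac12$. So the coefficients converge in $L^1$, uniformly for $|k|\leq k_*$, to those of (\ref{eq:limit}). By Lemma \ref{lem:bessel} and continuous dependence, $w$ exists up to $r=1$ and $w(1)\geq c$. This proves (\ref{eq:ric}), and (\ref{eq:sq}) gives the lower bound in (\ref{eq:k4}).

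For the upper bound take $\xi=1$, which can be cut off near $r=0$ at arbitrarily small cost. Subtracting $(k^2Y/D)'$, with $w=0$ in (\ref{eq:sub}), we find $\caln_{1,k}(1)=k^4\int_0^1(r^3B_z^2+2r\omega/D)D^{-1}dr$. $\Box$\\[2mm]
We now fix $\ep$ once and for all. From here on constants may depend on it.

\section{Proof of Proposition \ref{prop:ring}}\label{sec:ring}

\subsection{Bending the column}

As in \cite{DEP}, we solve an overdetermined Grad--Shafranov problem by perturbation. Let $\psi_0$ be the flux function of the column and $\sigma_b=\psi_0(1)$. Write $J_z=j(\psi_0)$ and $B_z=G_0(\psi_0)$, and extend $j,G_0$ smoothly. We seek (\ref{eq:B}) with $G=\sqrt\tau\,G_0$ and $p'=-j-\tau G_0G_0'$ for a constant $\tau$. With $\lambda=\tau\delta$, (\ref{eq:GS}) and the boundary conditions become
\begin{equation}\label{eq:GS2}
\begin{aligned}
&\Delta\psi-\delta\varpi^{-1}\partial_1\psi-\varpi^2j(\psi)=\lambda(2y_1+\delta y_1^2)G_0G_0'(\psi)\quad\text{in }\Sigma,\\
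&\psi=\sigma_b,\qquad|\nabla\psi|=c_b\varpi\quad\text{on }\partial\Sigma,
\end{aligned}
\end{equation}
where we set $p(\sigma_b)=-c_b^2/2$. The unknowns are $\psi$ and $\Sigma=\{r<1+\eta(\theta)\}$, both of class $C^{3,1/2}$ and even in $y_2$, and the numbers $\lambda,c_b$. We normalize $\psi(0)=\partial_1\psi(0)=0$.

Pull the problem back to $\mathbb D$ by a radial stretching near the boundary. Linearize at the column, where $\delta=\lambda=0$. In terms of the Eulerian variation $\dot\psi$ we have $\dot\eta=-\dot\psi/\psi_0'(1)$, and
\begin{equation}\label{eq:lin}
\begin{aligned}
\Delta\dot\psi-j'(\psi_0)\dot\psi-2\dot\lambda y_1G_0G_0'&=\dot\delta\,(\partial_1\psi_0+2y_1j)&&\text{in }\mathbb D,\\
\partial_r\dot\psi-(\psi_0''/\psi_0')\dot\psi-\dot c_b&=\dot\delta\,\psi_0'y_1&&\text{on }\partial\mathbb D.
\end{aligned}
\end{equation}
The function $\partial_1\psi_0$ solves the homogeneous Robin problem. Testing with it, the term $\pi\dot\delta I(1)^2$ appears on both sides and cancels, and we are left with
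\begin{equation}\label{eq:solv}
2\dot\lambda\int_0^1B_z^2r\,dr=\dot\delta\int_0^1B_\theta^2r\,dr,\qquad\text{that is,}\quad\dot\lambda=\dot\delta
\end{equation}
by (\ref{eq:T}).

The left side of (\ref{eq:lin}), together with the two normalizations, is a Fredholm operator of index zero in $(\dot\psi,\dot\lambda,\dot c_b)$. We check that it is injective. If $\dot\delta=0$, then $\dot\lambda=0$ by (\ref{eq:solv}). The radial part of $\dot\psi$ vanishes because $\dot\psi(0)=0$, and then $\dot c_b=0$. A component $\psi_0'\xi(r)\cos m\theta$ with $m\geq1$ satisfies
\[
\int_0^1B_\theta^2\big(\xi'^2+(m^2-1)r^{-2}\xi^2\big)r\,dr=0.
\]
So $\dot\psi$ is a multiple of $\partial_1\psi_0$, and $\partial_1\dot\psi(0)=0$ forces $\dot\psi=0$.

The implicit function theorem gives solutions $(\psi_\delta,\Sigma_\delta,\lambda,c_b)$ which depend smoothly on $\delta$, for small $\delta$ of either sign. Near the boundary, the partial hodograph transform turns (\ref{eq:GS2}) into an elliptic problem with an oblique boundary condition \cite{KN}. Schauder estimates then bound all derivatives in $y$ uniformly in $\delta$, and the solution is jointly smooth. By (\ref{eq:solv}), $\tau=\lambda/\delta$ is smooth with $\tau(0)=1$. The properties in (i) hold for the column, hence for small $\delta$.

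Since $\psi_\delta$ has a nondegenerate minimum with value $0$ at the origin, and no other critical point, there is a smooth field $v_\delta$ with $\partial_\delta\psi_\delta+v_\delta\cdot\nabla\psi_\delta=0$. Its flow gives diffeomorphisms
\[
\Theta_\delta:\overline{\mathbb D}\to\overline{\Sigma}_\delta,\qquad\psi_\delta\circ\Theta_\delta=\psi_0,\qquad\Theta_0=\id.
\]
By local uniqueness the solution is invariant under
\begin{equation}\label{eq:par}
(\delta,y)\mapsto(-\delta,-y).
\end{equation}
Averaging $v_\delta$, we make $\Theta_\delta$ commute with this symmetry. On $\overline\Sigma_\delta$, all constructions below then commute with it too.

\subsection{Construction of the potentials}

For interior $f$, extend $\phi_f=f(\psi)G(\psi)/\varpi$ by zero and define the one-form
\[
A_f=\Big(\int_0^1\phi_f(sy)\,s\,ds\Big)(y_1dy_2-y_2dy_1)+\Big(\int_\psi^{\sigma_b}f\Big)dz.
\]
Its curl is $f(\psi)B$. To make it smooth on the axis of revolution, pull the first term back by $y\mapsto(\iota(y_1),y_2)$. Here $\iota$ is smooth, $\iota(y_1)=y_1$ for $y_1\geq-3$, $\iota$ is constant for $y_1\leq-5$, and $0\leq\iota'\leq1$. This does not change the curl.

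We keep $g,\vartheta,f_0$ as the same functions of $\sigma$ as in section \ref{sec:col}, and adjust $h$ and $\kappa$. Let $2\pi I(\sigma)$ be the circulation of $B$ around the meridional curve $\psi=\sigma$. Let $2\pi\Gamma_f(\sigma)$ be the flux of $f(\psi)B$ through the disc which it bounds. Using $\Theta_\delta$, we see that these are smooth in $(\sigma,\delta)$ and vanish at $\sigma=0$. The zero of $\Gamma_g$ is simple, and it is the only one. Hence
\[
\hat\Gamma=\frac1{\Gamma_g}\int_0^\sigma I\,d\Gamma_1,\qquad h=\frac{I-g\hat\Gamma}{\Gamma_g},\qquad\kappa=G-h\int_\sigma^{\sigma_b}g-g\int_\sigma^{\sigma_b}\vartheta h
\]
are smooth, and for $\delta=0$ they agree with section \ref{sec:col}. Differentiating $\Gamma_g\hat\Gamma$ gives $\hat\Gamma=\Gamma_h$, so that $I=h\Gamma_g+g\Gamma_{\vartheta h}$. The support conditions in (ii) are unchanged.

Consider the one-form $\zeta=B-h(\psi)A_g-g(\psi)A_{\vartheta h}-\kappa(\psi)A_{f_0}$ on $\overline\Omega$. It vanishes for $\delta=0$. By the choice of $\kappa$ it has no $dz$ component, and by the choice of $h$ it has no circulation around the level curves of $\psi$. Pull it back to $\overline{\mathbb D}$ by $\Theta_\delta$ and put
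\[
\chi_0(r,\theta)=\frac1{2\pi}\int_0^{2\pi}\theta'\,\zeta(\partial_\theta)(r,\theta+\theta')\,d\theta'.
\]
This function is smooth, and $\zeta-d\chi_0$ annihilates $\partial_\theta$. So $\zeta-d\chi_0$ is a smooth multiple of $y\cdot dy$, and $\zeta=d\chi_0+\chi_1d\psi$ with $\chi_0,\chi_1=O(\delta)$ in every $C^n$. Let $\chi_*=\chi_0+(\psi-\sigma)\chi_1$ on $\overline\Sigma_\delta$, and extend it smoothly with support in $|y|<2$ and the same bounds. Then $A(x,\psi(x))=B(x)$. On $\{\psi\geq\max\supp g\}$ we have $A_g\cdot B=B_\theta/r+O(\delta)>0$. This proves (ii).

For (iii), (\ref{eq:mu}) gives $\curl B=\mu B+\nabla\psi\times\partial_\sigma A$. The force balance thus reads $p'=-B\cdot\partial_\sigma A$, which says that $W_\sigma=0$ on the graph. Since also $W=0$ there, the quotient $W/(\sigma-\psi)^2$ is continuous in $(y,\sigma,\delta)$ for $y\in\overline\Sigma_\delta$. It is positive for small $\delta$ by Lemma \ref{lem:W}. Outside the column $W=-p(\sigma)-h(\sigma)^2/(2r^2)$ with $h\geq1$. So for small $\delta$ we still have $\partial_rW\geq c$ between $\partial\Sigma_\delta$ and $r=3$. For $r\geq3$ we have $|A|\leq h/3+O(\delta)$ and $-p\geq h^2/2-O(\delta)$, so $W\geq c$. This proves (\ref{eq:W}). $\Box$

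\section{Proof of Proposition \ref{prop:lin}}\label{sec:lin}

\subsection{Reduction to the cross section}

We complexify and expand in modes $e^{ikz}$, $k\in\delta\mathbb Z$. These are orthogonal for $\calq$. Pull back to $\mathbb D$ by $\Theta_\delta$, treating $B$ and $Q$ as two-forms, and $X$ and $\eta|\nabla\psi|$ as functions. The constraints and the helicities do not involve the metric, and $B$ becomes
\[
B_\theta e_\theta+\Upsilon B_ze_z.
\]
Here $B_\theta,B_z$ are the profiles of the column, and $\Upsilon(y,\delta)$ is smooth with $\Upsilon(\cdot,0)=1$. Let $\langle\cdot\rangle$ be the mean in $\theta$. In (\ref{eq:C1}) it suffices to take $\chi=\chi_0(x)+(\sigma-\psi)\chi_1(x)$. Also, the flux of $V_f$ through a section is independent of $z$, and it vanishes by (\ref{eq:C2}). So the amplitude of the mode $k$ satisfies, in the weak sense,
\begin{equation}\label{eq:Hk}
\begin{gathered}
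\divg_yQ_\perp+ikQ_z=0,\qquad Q_r|_{r=1}=B_\theta\partial_\theta\eta,\qquad Q_r=\frac{\partial_\theta X}r+\frac{ik\Upsilon B_zX}{B_\theta},\\
\frac1r\int_0^r\langle Q_z\rangle s\,ds+\frac{B_z\langle\Upsilon X\rangle}{B_\theta}=0.
\end{gathered}
\end{equation}
For every real $k$ and small $\delta$ of either sign, these equations define a closed subspace $\calh(k,\delta)$ of the fixed space $\mathcal L=L^2(\mathbb D)^4\times L^2(\partial\mathbb D)$.

Let $\Delta_N^{-1}$ and $\Delta_D^{-1}$ be the Neumann and Dirichlet inverses on $\mathbb D$; in the first we subtract the mean. On $\calh(k,\delta)$ the field $V=V_f$ has the vector potential
\[
\big(e_z\times\nabla\Delta_N^{-1}V_z,\ -\Delta_D^{-1}\curl_yV_\perp\big)e^{ikz}.
\]
Its tangential trace is zero, so it can be used to compute $H$. Therefore, per unit length in $z$, $\calq$ is the restriction to $\calh(k,\delta)$ of a Hermitian form $\calq_\delta=P_\delta-K_\delta$ on $\mathcal L$ which \emph{does not depend on $k$}. Both parts are smooth in $\delta$, $P_\delta$ is coercive, and $K_\delta$ is compact. Moreover $K_\delta(u)=0$ if $(V_f)_z=0$ for all interior $f$.

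Near $(k,\delta)=(0,0)$ the subspaces vary smoothly. To see this, let $\phi=\Delta_N^{-1}Q_z$, let $\partial_\theta^{-1}$ act on the part with zero mean in $\theta$, and define
\[
U(k,\delta)u=\Big(Q_\perp+ik\nabla\phi,\ Q_z,\ X+ikr\,\partial_\theta^{-1}\Big(\partial_r\phi+\frac{\Upsilon B_zX}{B_\theta}\Big)+\langle(\Upsilon-1)X\rangle,\ \eta\Big).
\]
Since $r/B_\theta$ is bounded, $U$ is a smooth family of bounded operators on $\mathcal L$, with $U(0,0)=\id$. The last condition in (\ref{eq:Hk}) holds for $u$ at $(k,\delta)$ exactly when it holds for $Uu$ at $(0,0)$. It implies $\int_{\mathbb D}Q_z=0$ and $\langle\partial_r\phi+\Upsilon B_zX/B_\theta\rangle=0$, and then the other three conditions correspond as well. Hence
\begin{equation}\label{eq:U}
\calh(k,\delta)=U(k,\delta)^{-1}\calh(0,0).
\end{equation}
Finally we define $\pi u=\int_{\partial\Sigma_\delta}\eta\,y\,ds\in\mathbb C^2$, computed before the pull back.

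\subsection{Positivity for the column}

\begin{lemma}\label{lem:col}
For $k\neq0$, $\calq_0$ is positive on $\calh(k,0)\setminus\{0\}$. For $k=0$ it is positive on the nonzero elements with $\pi u=0$. For $|k|\leq1$, the infimum of $\calq_0$ over $\{u\in\calh(k,0):\pi u=\mathbf c\}$ is comparable to $k^4|\mathbf c|^2$.
\end{lemma}
\textit{Proof: }It suffices to treat a single mode $e^{i(m\theta+kz)}$. Put $\xi=X/B_\theta$, and let first $(m,k)\neq(0,0)$. The constraints give $Q_r=iF\xi$ and $(rQ_r)'=-i(mQ_\theta+krQ_z)$. If $m\neq0$, then $F(1)\neq0$ and $\eta=\xi(1)$. If $m=0$, then $\eta$ is free and only adds a positive multiple of $|\eta|^2$ to $\calq_0$. The component $Q_*$ of $Q$ orthogonal to $e_r$ and to $(m/r)e_\theta+ke_z$ is unconstrained.

Elements with $\xi,Q_*\in C_c^\infty((0,1])$ are dense. Indeed, cutting $\xi$ off at radius $\varrho$ changes $u$ by at most $C\Vert(Q,X)\Vert_{L^2(r<2\varrho)}$; for $m=0$ one uses $rB_z\xi=-\int_0^rQ_zs\,ds$ here. Away from the origin, $\xi\in L^2$ and $F\xi\in H^1$, and mollification converges in both norms by Friedrichs' commutator lemma.

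For such smooth elements $Q=\curl\cala$ with $\cala=\xi e_r\times B+\zeta e_r$, where $\zeta$ is arbitrary:
\[
Q=\big(iF\xi,\ ik\zeta-(B_\theta\xi)',\ -r^{-1}(rB_z\xi)'-imr^{-1}\zeta\big).
\]
As in (\ref{eq:Kxi}), $K_0=\re\int_{\mathbb D}\mu\,\cala\cdot\overline Q$. The formula for $Q$ gives
\[
-\re\cala\cdot\overline Q=2\re\xi(B\times e_r)\cdot\overline Q+(J\cdot B-2B_\theta B_z/r)|\xi|^2.
\]
By (\ref{eq:Acyl}) and (\ref{eq:Wr}), on the diagonal $s=r$ we have
\[
\partial_sA=(J-\mu B)\times e_r,\qquad W_{ss}=-W_{rs}=\mu(J\cdot B-\mu|B|^2)-2B_\theta(J_z-\mu B_z)/r.
\]
On substitution all terms containing $\mu$ cancel, and we obtain the classical expression
\begin{equation}\label{eq:dW}
\frac{\calq_0(u)}{2\pi}=\int_0^1\Big(|Q+\xi J\times e_r|^2-\frac{2J_zB_\theta}r|\xi|^2\Big)r\,dr+B_\theta(1)^2|\eta|^2.
\end{equation}

For $m\neq0$ the minimum over $\zeta$ is
\[
\caln_{m,k}(\xi)=\caln_{1,k/m}(\xi)+(1-m^{-2})\int_0^1F^2|\xi|^2r\,dr.
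\]
For $m=0$ it is at least
\[
\int_0^1\Big(B_z^2\frac{|(r\xi)'|^2}{r^2}+k^2B_z^2|\xi|^2-\frac{2J_zB_\theta}r|\xi|^2\Big)r\,dr.
\]
For $t\geq t_2$ the last term is positive. For $t\leq t_2$ it is strictly dominated by the first, since $B_z^2\geq c\Lambda^2\ep^{-2}$, $|J_zB_\theta/r|\leq C\ep^{-4}$ and $|\xi(r)|^2\leq\frac12\int_0^r|(s\xi)'|^2s^{-1}ds$. These constants are independent of $\ep$, which we may assume was chosen small enough.

Thus, by Lemma \ref{lem:kink}, $\calq_0(u)\geq\int\rho|\xi|^2$ for some $\rho>0$ a.e., except when $(m,k)=(\pm1,0)$. By density and Fatou's lemma this holds for all $u$. So $\calq_0(u)\leq0$ forces $\xi=0$, and then $u=0$ by (\ref{eq:dW}). In the exceptional case $\caln_{\pm1,0}=\int rB_\theta^2|\xi'|^2$. Then $\calq_0(u)\leq0$ forces $\xi\equiv\eta$, which vanishes if $\pi u=0$.

If $(m,k)=(0,0)$, then $Q_r=0$. Replacing $Q_r$ by $iB_z\xi$ produces an element of $\calh(1,0)$. This leaves $K_0$ unchanged and adds $\int_{\mathbb D}B_z^2|\xi|^2$ to $P_0$. That is precisely the term which we did not use in the case $m=0$, so the same conclusion holds.

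Finally, $\pi$ involves only the modes $m=\pm1$, so the last statement follows from (\ref{eq:k4}). $\Box$

\begin{lemma}\label{lem:high}
For every $k_0>0$ there is $\delta_0>0$ such that $\calq_\delta$ is positive on $\calh(k,\delta)\setminus\{0\}$ whenever $|k|\geq k_0$ and $|\delta|\leq\delta_0$.
\end{lemma}
\textit{Proof: }Otherwise there are $\delta_j\to0$, $|k_j|\geq k_0$ and $u_j\in\calh(k_j,\delta_j)$ with $P_{\delta_j}(u_j)=1\leq K_{\delta_j}(u_j)$. A weak limit $u$ satisfies $P_0(u)\leq1\leq K_0(u)$. If a subsequence of $k_j$ converges to $k$, then $u\in\calh(k,0)$, contrary to Lemma \ref{lem:col}. If $|k_j|\to\infty$, then $(V_f)_z=ik_j^{-1}\divg_y(V_f)_\perp$ tends weakly to zero for each interior $f$. So $K_0(u)=0$, again a contradiction. $\Box$

\subsection{Identities from rigid motions}

\begin{lemma}\label{lem:rigid}
Let $\delta>0$.\\
(i) If $\xi$ is a Killing field, then $\calq(u_\xi,u)=0$ for all $u\in\calh$.\\
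(ii) Let $E_1,E_2,E_3$ be the standard basis of $\mathbb R^3$, and let $u_\nu\in\calh(\delta+\nu,\delta)$ be the amplitude generated by the displacement $e^{i\nu z}(E_1-iE_2)$. Then $\calq_\delta(u_\nu)=O(\nu^2)$ as $\nu\to0$.
\end{lemma}
\textit{Proof: }(i) Let $L_\xi$ be the Lie derivative in $x$ at fixed $\sigma$, and let $\chi=\xi\cdot A$. By Cartan's formula and (\ref{eq:mu}), $L_\xi A=\nabla_x\chi-\mu\,\xi\times B$. Write $u_\xi=(Q_\xi,X_\xi,\eta_\xi)$, so that $Q_\xi=-L_\xi B$. Differentiate the identities $A(x,\psi)=B$ and $W_\sigma(x,\psi)=0$ along $\xi$. Since $\xi$ is Killing, we get
\[
\begin{gathered}
Q_\xi+X_\xi\partial_\sigma A=-L_\xi A,\\
W_{\sigma\sigma}X_\xi=\partial_\sigma(A\cdot L_\xi A)=\partial_\sigma A\cdot L_\xi A+B\cdot\nabla_x\partial_\sigma\chi.
\end{gathered}
\]
From $\nabla_xW=0$ on the graph we get $B\cdot\nabla_x\chi=B\cdot L_\xi A=\xi\cdot\nabla q$, which equals $-a\eta_\xi$ on $\partial\Omega$. Together with (\ref{eq:Kxi}), these identities show that $-\calq(u_\xi,u)$ is the left side of (\ref{eq:C1}).

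(ii) Let $\cala_l=E_l\times B$ and $Z_l=-\partial_{x_l}A$, and put $\cala=\cala_1-i\cala_2$, $Z=Z_1-iZ_2$. Then $u_\nu=u_0+(i\nu\nabla z\times\cala,0,0)$, and $K_\delta(u_\nu)$ is given by the local formula (\ref{eq:Kxi}). Hence $\calq_\delta(u_\nu)$ is a quadratic polynomial in $\nu$. Its constant term is zero by (i). Its linear coefficient is proportional to
\[
\re\int_\Omega(2Z-\mu\cala)\cdot\overline{i\nabla z\times\cala}\,dx=-2\int_\Omega\nabla z\cdot\big(\cala_1\times Z_2-\cala_2\times Z_1-\mu\,\cala_1\times\cala_2\big)dx.
\]
We have $B\cdot Z_l=-\partial_{x_l}q$ and $\curl_xA=\mu B$. Therefore
\[
\cala_1\times Z_2-\cala_2\times Z_1=\mu(B\cdot E_3)B+\curl(qE_3),\qquad\cala_1\times\cala_2=(B\cdot E_3)B.
\]
What remains is a multiple of $\int_\Omega\nabla z\cdot\curl(qE_3)\,dx$. This vanishes because $q=0$ on $\partial\Omega$. $\Box$

\subsection{Completion of the proof}

By Lemma \ref{lem:col} and the compactness of $K_0$, the form $\calq_0$ is coercive on $\calh(0,0)\cap\ker\pi$. Moreover $\pi$ maps $\calh(0,0)$ onto $\mathbb C^2$. By (\ref{eq:U}) both facts persist for small $(k,\delta)$. Hence
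\[
\overline{\mathbf c}\cdot M(k,\delta)\mathbf c=\min\{\calq_\delta(u):u\in\calh(k,\delta),\ \pi u=\mathbf c\}
\]
defines a smooth Hermitian $2\times2$ matrix, and the minimizer is unique. Complex conjugation and the symmetry (\ref{eq:par}) give
\[
M(-k,\delta)=\overline{M(k,\delta)},\qquad M(k,-\delta)=M(k,\delta).
\]
In particular $M_{11}$ and $M_{22}$ are even in $k$. By Lemma \ref{lem:col}, $M(k,0)=k^4M_4+O(k^5)$ with $M_4$ positive definite. The matrix $M_4$ is real, symmetric, and commutes with rotations of $y$. So $M_4=m_0\,\id$ with $m_0>0$.

Now let $\delta>0$. The translation $E_3$ has $k=0$ and $\pi u=(0,|\Sigma_\delta|)$. The translation $E_1-iE_2$ has $k=\delta$ and $\pi u=(|\Sigma_\delta|,0)$. The rotation $x_3(E_1-iE_2)-(x_1-ix_2)E_3$ has $k=\delta$, and the second component of its $\pi u$ is $-\int_{\Sigma_\delta}(\delta^{-1}+y_1)dy\neq0$. By Lemma \ref{lem:rigid}(i) these three elements are minimizers, and
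\[
M(\pm\delta,\delta)=0,\qquad M_{12}(0,\delta)=M_{22}(0,\delta)=0.
\]
By Lemma \ref{lem:rigid}(ii), $M_{11}(\delta+\nu,\delta)\leq C\nu^2$ for both signs of $\nu$. Hence $\partial_kM_{11}(\pm\delta,\delta)=0$.

As functions of $k$, and counting multiplicity, $M_{11}$ thus vanishes at $\delta,\delta,-\delta,-\delta$, $M_{22}$ vanishes at $0,0,\delta,-\delta$, and $M_{12}$ vanishes at $0,\delta,-\delta$. Taking divided differences, we obtain smooth functions $n_{ij}(k,\delta)$ with
\[
M_{11}=(k^2-\delta^2)^2n_{11},\qquad M_{22}=k^2(k^2-\delta^2)n_{22},\qquad M_{12}=k(k^2-\delta^2)n_{12}.
\]
Comparison with $\delta=0$ gives $n_{11}(0,0)=n_{22}(0,0)=m_0$ and $n_{12}(k,0)=O(k^2)$. Since $n_{12}$ is even in $\delta$, we have $n_{12}=O(k^2+\delta^2)$. Therefore there is $k_0>0$ such that
\[
M(k,\delta)\geq\tfrac14m_0k^4\,\id\qquad\text{for }2\delta\leq|k|\leq k_0.
\]
Choose $\delta$ so small that Lemma \ref{lem:high} applies with this $k_0$. Then $\calq$ is positive on all modes $k\in\delta\mathbb Z$ with $|k|\geq2\delta$. For $k=\pm\delta$ we have $M=0$. For $k=0$ we have $M=\mathrm{diag}(\delta^4n_{11},0)$ with $n_{11}>0$. So $\calq\geq0$ on these three modes, and its null vectors are the minimizers with $\mathbf c\in\ker M$. They are spanned by the rigid motions listed above and their conjugates. $\Box$

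\appendix

\section{A Riccati equation}

\begin{lemma}\label{lem:bessel}
For every $k\in\mathbb R$, the solution of
\begin{equation}\label{eq:limit}
w'=\frac{2r\omega}{1+k^2r^2}-r(\omega-1)^2,\qquad\omega=\log\frac1r+k^2w,\qquad w(0)=0,
\end{equation}
exists on $[0,1]$ and satisfies $w(1)>0$.
\end{lemma}
\textit{Proof: }For $k=0$, integration gives $w(1)=\frac14$. For $k\neq0$ put $x=kr$. The equation becomes
\begin{equation}\label{eq:om}
r\omega'=-1+\frac{2x^2\omega}{1+x^2}-x^2(\omega-1)^2.
\end{equation}
Let $c_j=(x/2)^{2j}/(j!)^2$, $H_j=1+\frac12+\cdots+\frac1j$ and $H_0=0$. The function
\[
\mathcal U=\sum_{j\geq0}c_j\Big(\log\frac1r+H_j\Big)
\]
solves the modified Bessel equation $r(r\mathcal U')'=x^2\mathcal U$. Since $x^2c_{j-1}=4j^2c_j$, on $(0,1]$ we have
\[
x^2\mathcal U-r\mathcal U'=1+\sum_{j\geq1}c_j\Big[(4j^2-2j)\Big(\log\frac1r+H_{j-1}\Big)-1\Big]\geq1-\frac{x^2}4+\frac{11x^4}{64}>0.
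\]
The quotient $\mathcal Z=r\mathcal U'/\mathcal U$ satisfies $r\mathcal Z'=x^2-\mathcal Z^2$. It follows that
\[
\omega=\frac{1+x^2}{x^2-\mathcal Z}=\frac{(1+x^2)\,\mathcal U}{x^2\mathcal U-r\mathcal U'}
\]
solves (\ref{eq:om}) on $(0,1]$. As $r\to0$ we have $\omega=\log(1/r)+o(1)$, so $w(0)=0$. Finally $k^2w(1)=\omega(1)>0$, because $\mathcal U(1)>0$. $\Box$

\end{document}
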